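\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\Acc}{\mathit{Acc}}
\newcommand{\Rej}{\mathit{Rej}}

\begin{document}

\title{Upper Expectations and the Undecidability\\ of Rank-One Convex Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The lamination, rank-one convex and quasiconvex hulls of a set of matrices describe the averages of oscillating gradients with values in that set. Exact algorithms for these hulls are known only for special classes of finite sets. We prove that no general algorithm exists. For some $N$ there is a fixed finite set of rational $N\times2$ matrices for which membership in each of the three hulls is undecidable, and none of the three is semialgebraic. It is also undecidable whether a finitely supported measure is a laminate, and whether a finite set without rank-one connections has a nontrivial hull. As a consequence, no algorithm decides whether a randomized two-party function has a perfectly secure protocol. The proofs treat slices of a hull as convex sets of probability distributions and bound their upper expectations.

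\keywords{Rank-One Convexity, Laminates, Undecidability, Secure Computation.}
\end{abstract}

\section{Introduction}

A sequence of maps whose gradients approach a set $K$ of matrices may oscillate, so that the gradient of its weak limit lies outside $K$. This phenomenon explains the microstructure of crystals \cite{BJ} and drives the construction of irregular solutions of elliptic systems \cite{MS}. The possible limits are described by the \emph{quasiconvex hull} $K^{\qc}$. In practice this set is approached from the inside, through the \emph{lamination hull} $K^{\lc}$ and the \emph{rank-one convex hull} $K^{\rc}$. Already for finite $K$ these sets are subtle: four matrices, no two of which differ by rank one, can have an infinite rank-one convex hull \cite{Tartar}.

For a finite set $K$ of rational matrices one would like to decide the following questions. \textbf{Q1)} Does a given matrix belong to the hull of $K$? A related problem is whether the hull is always semialgebraic. \textbf{Q2)} Is a given probability measure on $K$ a \emph{laminate}, that is, a limit of repeated splittings along rank-one lines? \textbf{Q3)} Does $K$ admit any microstructure, that is, is its hull larger than $K$? The search for such algorithms was taken up by Matou\v{s}ek and Plech\'a\v{c} \cite{MP}, and is among the problems raised by Kirchheim, M\"uller and \v{S}ver\'ak \cite{KMS}. The same geometry underlies an old problem in cryptography. \textbf{Q4)} Does a given randomized two-party function have a perfectly secure protocol?

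The best earlier results known to us are positive and concern special cases. For Q1 there are algorithms for diagonal matrices \cite{MP} and for finitely many directions in the plane \cite{FM}. Meroni and Rai\c{t}\u{a} \cite{MR} proved that the rank-one convex hull of finitely many triangular $2\times2$ matrices is semialgebraic, and gave evidence that this fails for more general notions of directional convexity. Basu, Khorasgani, Maji and Nguyen \cite{BKMN2} computed semialgebraic lamination hulls for a family of cones generalizing separate convexity. For $2\times2$ matrices, Q3 reduces to an inspection of subsets with at most four elements \cite{Sz,FS}. Question Q4 was settled for deterministic functions by Beaver and Kushilevitz \cite{Beaver,Kush}. For randomized functions it is decidable when a bound on the number of rounds is given \cite{BKMN}, and that work leaves the general case open. We are not aware of an earlier undecidability result for any of the four questions.

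\paragraph{Contributions.}
We show that Q1--Q4 are all undecidable. For Q1--Q3 it suffices to consider matrices with two columns and a fixed number of rows.

We borrow a viewpoint from Mio's treatment of probabilistic nondeterministic systems \cite{Mio}. There a closed convex set of distributions is handled through its \emph{upper expectations} on real-valued \emph{experiments}, which detect more than the probabilities of events do. We arrange for certain slices of a hull to be convex sets of distributions on three points. We never compute these slices. Instead we carry a bound on one upper expectation from slice to slice, using bilinear functions. These resemble Mio's experiments on a product, which become experiments on one factor when the other is fixed.

Section~\ref{sec:prelim} reduces the problems to bi-convexity in the sense of Aumann and Hart \cite{AH}. Section~\ref{sec:networks} builds a finite set of matrices from a network of rules and shows how upper expectations propagate through it. In Section~\ref{sec:hulls} we simulate counter machines and settle Q1. We also exhibit $33$ matrices of size $19\times2$ whose rank-one convex hull meets a parabola in a Cantor set. Section~\ref{sec:laminates} settles Q2 and Q4, and Section~\ref{sec:trivial} settles Q3.

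\section{Elementary Notions of Directional Convexity}\label{sec:prelim}

We refer to \cite{MullerNotes} for background. The \emph{hull} of a compact set $K$ with respect to a class of functions is the set of points $z$ such that $F(z)\leq\max_KF$ for all $F$ in the class.

\begin{definition}
A continuous $F:\R^{m\times n}\to\R$ is \emph{rank-one convex} if it is convex on every line whose direction has rank one. It is \emph{quasiconvex} if $F(A)\leq\int_{[0,1]^n}F(A+Du)$ for all $A$ and all smooth $\mathbb{Z}^n$-periodic $u:\R^n\to\R^m$. The corresponding hulls are $K^{\rc}$ and $K^{\qc}$.
\end{definition}

\begin{definition}
Consider a finite binary tree labeled by matrices, in which siblings differ by rank at most one and every parent is a specified convex combination of its children. Multiplying the coefficients along branches gives a probability measure on the labels of the leaves, called a \emph{prelaminate}. The set of barycenters of prelaminates supported in $K$ is $K^{\lc}$.
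\end{definition}

Quasiconvex functions are rank-one convex, so $K^{\lc}\subseteq K^{\rc}\subseteq K^{\qc}\subseteq\conv K$. A compactly supported probability measure is a \emph{laminate} exactly when it satisfies Jensen's inequality for all rank-one convex functions \cite{Pedregal}. It is a (homogeneous) \emph{gradient Young measure} exactly when it does so for all quasiconvex functions \cite{KP}. Thus prelaminates are laminates, and laminates are gradient Young measures. The set $K^{\rc}$ consists of the barycenters of the laminates supported in $K$ \cite{MullerNotes}.

We work inside one subspace. Given Euclidean spaces $X$ and $Y$ of total dimension $N$, identify $(x,y)\in X\times Y$ with the $N\times2$ matrix
$\left(\begin{smallmatrix}x&0\\0&y\end{smallmatrix}\right)$.
Two distinct points differ by rank one, or are \emph{rank-one connected}, exactly when they share a component. Every finite convex combination of points with a common component is therefore a prelaminate.

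\begin{definition}
A \emph{test} is a continuous $\varphi:X\times Y\to\R$ which is convex in each argument. For a nonempty finite $K\subseteq X\times Y$, we write $\widehat K$ for its hull with respect to tests.
\end{definition}

The set $\widehat K$ is compact. We use three simple facts.
\begin{description}
\item[(T1)] A function which is affine in each argument and vanishes on $K$ vanishes on $\widehat K$. Indeed, both it and its negative are tests.
\item[(T2)] If a compact set $Q$ misses $\widehat K$ and $c\in\R$, some test $\varphi\geq0$ vanishes on $K$ and exceeds $c$ on $Q$. By compactness, the maximum of $0$ and finitely many rescaled separating tests will do.
\item[(T3)] If $O$ is open and the tests $\varphi,\psi$ satisfy $\varphi>\psi$ on $\partial O$, then the function equal to $\max(\varphi,\psi)$ on $O$ and to $\varphi$ elsewhere is a test. This holds because convexity on a line is a local property.
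\end{description}

For diagonal $2\times2$ matrices, the next result is M\"uller's theorem \cite{MullerDiag}. We need vector components, so we give a proof. It combines a quadratic penalty, as in \cite{Sverak}, with the familiar method of monotonicity along the heat flow (see, e.g., \cite{PV}).

\begin{proposition}\label{prop:qc}
Every test is, on each compact subset of $X\times Y$, a uniform limit of quasiconvex functions on $\R^{N\times2}$. Hence $K^{\rc}=K^{\qc}=\widehat K$, and gradient Young measures on $K$ satisfy Jensen's inequality for all tests.
\end{proposition}
\begin{proof}
Let $\varphi$ be a test. Choose $c_1,c_2>0$ so that $c_1|z|^2-c_2$ is below $\varphi$ on a ball containing the compact set and above $\varphi$ on a larger sphere. Glue the two functions by (T3) and mollify. We may thus assume that $\varphi$ is smooth and $\|D^2\varphi\|\leq M$ everywhere.

Write a matrix as $\left(\begin{smallmatrix}x&x'\\y'&y\end{smallmatrix}\right)$, and put $w=(x,y)$ and $w'=(x',y')$. We claim that
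\[
F=\varphi(w)+\frac{\varepsilon}{2}|w|^2+\frac{M^2}{2\varepsilon}|w'|^2
\]
is quasiconvex for every $\varepsilon>0$. Let $u_t$ be the heat flow of a smooth periodic map $u$, and let $G=A+Du_t$. The blocks of $G$ satisfy $\partial_1y=\partial_2y'$ and $\partial_2x=\partial_1x'$. Since $D^2\varphi$ is nonnegative in the directions $(\partial_1x,0)$ and $(0,\partial_2y)$,
\begin{align*}
D^2\varphi[\partial_1w,\partial_1w]&\geq-2M|\partial_1y||\partial_1w|\geq-\varepsilon|\partial_1w|^2-\tfrac{M^2}{\varepsilon}|\partial_2y'|^2,\\
D^2\varphi[\partial_2w,\partial_2w]&\geq-2M|\partial_2x||\partial_2w|\geq-\varepsilon|\partial_2w|^2-\tfrac{M^2}{\varepsilon}|\partial_1x'|^2.
\end{align*}
Integration by parts gives $\frac{d}{dt}\int F(G)=-\sum_k\int D^2F[\partial_kG,\partial_kG]\leq0$. As $G\to A$ uniformly for $t\to\infty$, the claim follows. Letting $\varepsilon\to0$ proves the first assertion.

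Applying it on $\conv K$ gives $K^{\qc}\subseteq\widehat K$ and the statement about measures. Finally, $\widehat K\subseteq K^{\rc}$ because rank-one convex functions restrict to tests. \qed
\end{proof}

We also need a form of the locality principle of Kirchheim and Matou\v{s}ek \cite{Kirchheim,Matousek}.

\begin{lemma}[Locality]\label{lem:local}
Let $\widehat K=H_1\cup H_2$ with $H_1,H_2$ closed. If a test $\psi$ is nonpositive on $H_1\cap K$ and on $H_1\cap H_2$, then it is nonpositive on $H_1$.
\end{lemma}
\begin{proof}
Fix $\varepsilon>0$. The compact set $P=\{z\in H_1\mid\psi(z)\geq\varepsilon\}$ misses $H_2$. Choose a bounded open $O\supseteq P$ whose closure misses $H_2$. The compact set $\{z\in\partial O\mid\psi(z)\geq\varepsilon\}$ then misses $\widehat K$. By (T2), some test $\varphi\geq0$ vanishes on $K$ and satisfies $\varphi>\psi-\varepsilon$ on $\partial O$.

Glue $\varphi$ and $\psi-\varepsilon$ by (T3). The resulting test is nonpositive on $K$, since $K\cap O\subseteq H_1$, and hence on $\widehat K$. So $\psi\leq\varepsilon$ on $P$, and therefore on $H_1$. \qed
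\end{proof}

\section{Networks and Upper Expectations}\label{sec:networks}

From now on a \emph{distribution} is a probability distribution on $\{0,1,2\}$, seen as a vector in $\R^3$. The Dirac distributions are $\delta_0,\delta_1,\delta_2$.

\begin{definition}[cf.\ \cite{Mio}]
An \emph{experiment} is a function $f:\{0,1,2\}\to\R$. For $u\in\R^3$ put $E_u(f)=\sum_iu(i)f(i)$. The \emph{upper expectation} of $A\subseteq\R^3$ is $ue_A(f)=\sup_{u\in A}E_u(f)$, with $\sup\emptyset=-\infty$.
\end{definition}

\begin{definition}
A \emph{network} has a finite set $S$ of states and a nonempty finite set $R$ of rules. A rule $r$ has a source $s_r\in S$, a set of targets $T_r\subseteq S\setminus\{s_r\}$, and a finite set $\Pi_r$ of pairs of rational distributions. We say that $r$ \emph{leaves} $s_r$ and \emph{enters} each $t\in T_r$. Writing $S_r=\{s_r\}\cup T_r$, we require $|S_r\cap S_{r'}|\leq1$ for $r\neq r'$.
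\end{definition}

Informally, a rule justifies a distribution $\mu$ at its source if $(\mu,\mu')\in\conv\Pi_r$ for some $\mu'$ which is justified at all of its targets.

Let $X=(\R^3)^R$, and let $Y=\R^S$ with basis $(e_s)_{s\in S}$. Write $[u]_r\in X$ for the vector whose block $r$ is $u$ and whose other blocks vanish. Put
\[
c_r=(1+|T_r|)\,e_{s_r}-\sum_{t\in T_r}e_t .
\]

\begin{definition}\label{def:K}
The set $K\subseteq X\times Y$ of a network consists of the following points:
\begin{description}
\item[(I)] $([\delta_i]_r,\,c_r)$, for $r\in R$ and $i\in\{0,1,2\}$;
\item[(II)] $(2[\mu]_{r'}-[\mu']_r,\,e_s)$, where $r'$ enters $s$, $r$ leaves $s$ and $(\mu,\mu')\in\Pi_r$.
\end{description}
If $r$ enters $s$, the \emph{slice} $A_{r,s}$ is the set $\{u\in\R^3\mid([u]_r,e_s)\in\widehat K\}$.
\end{definition}

Each application of a rule can be carried out by lamination.

\begin{lemma}\label{lem:split}
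Let $r'$ enter $s$, let $r$ leave $s$, and let $(\mu,\mu')\in\conv\Pi_r$. Then $([\mu]_{r'},e_s)$ is the barycenter of a prelaminate which places weight $\frac{1}{2(1+|T_r|)}$ at each $([\mu']_r,e_t)$, $t\in T_r$, and the remaining weight on $K$. If $(\mu,\mu')$ is given as a rational convex combination, all weights are rational and computable.
\end{lemma}
\begin{proof}
The point is the midpoint of $(2[\mu]_{r'}-[\mu']_r,e_s)$ and $([\mu']_r,e_s)$. The former is a convex combination of points of type (II). The latter is the average of $([\mu']_r,c_r)$ and the points $([\mu']_r,e_t)$. Finally, $([\mu']_r,c_r)$ is a convex combination of points of type (I). In each combination one component stays fixed. \qed
\end{proof}

To bound the hull from above, we first confine it to a union of simple pieces. Let $Z$ be the set of $(x,y)$ such that $x$ and $y$ both have coordinate sum $1$, and $y_sx_r=0$ whenever $s\notin S_r$. Here $x_r$ is block $r$ of $x$. The \emph{cells} are the closed sets
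\[
C_s=\{(x,y)\in Z\mid y=e_s\},\qquad D_r=\{(x,y)\in Z\mid x=[x_r]_r\}.
\]

\begin{lemma}\label{lem:cells}
The cells cover $\widehat K$. If two different cells meet, they are $C_s$ and $D_r$ with $s\in S_r$, and their common points have the form $([u]_r,e_s)$.
\end{lemma}
\begin{proof}
We have $K\subseteq Z$, so $\widehat K\subseteq Z$ by (T1). Let $(x,y)\in Z$. If $x$ has only one nonzero block, the point lies in some $D_r$. If it has two nonzero blocks $r,r'$, then $y$ is supported in $S_r\cap S_{r'}$, so $y=e_s$ for some $s$. The second assertion is immediate. \qed
\end{proof}

The following theorem is the main tool of the paper.

\begin{theorem}[Propagation]\label{thm:prop}
Let $s$ be a state and $f$ an experiment. Suppose that for every rule $r$ leaving $s$ there are experiments $g_{r,t}$, $t\in T_r$, such that $ue_{A_{r,t}}(g_{r,t})\leq0$ and
\begin{equation}\label{eq:step}
E_\mu(f)\leq\sum_{t\in T_r}E_{\mu'}(g_{r,t})\qquad\text{for all }(\mu,\mu')\in\Pi_r.
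\end{equation}
Then $ue_{A_{r',s}}(f)\leq0$ for every rule $r'$ entering $s$.
\end{theorem}
\begin{proof}
Fix $r'$ and a large constant $M$. Consider the bilinear test
\[
\psi(x,y)=\sum_{r\in R}\sum_{t\in S_r}y_t\,E_{x_r}(\theta_{r,t}),
\]
whose experiments are chosen as follows:
\begin{itemize}
\item $\theta_{r',s}=f$, and $\theta_{r',s_{r'}}$ is the constant $-M$;
\item $\theta_{r'',s}=-M$ for every other rule $r''$ entering $s$;
\item $\theta_{r,s}=2\sum_{t\in T_r}g_{r,t}$ and $\theta_{r,t}=2(1+|T_r|)g_{r,t}$, for $r$ leaving $s$ and $t\in T_r$;
\item all remaining experiments are $0$.
\end{itemize}
These clauses do not conflict, since no rule both enters and leaves $s$. Let $H_1$ be the part of $\widehat K$ lying in $C_s$, in $D_{r'}$, or in some $D_r$ with $r$ leaving $s$. Let $H_2$ be the part lying in the other cells.

By Lemma~\ref{lem:cells}, a point of $H_1\cap H_2$ has the form $([u]_r,e_t)$, and $\psi$ takes the value $E_u(\theta_{r,t})$ there. There are three cases.
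\begin{itemize}
\item If $t=s$ and $r\neq r'$ enters $s$, the value is $-M$.
\item If $r=r'$ and $t\neq s$, the value is $-M$ or $0$.
\item If $r$ leaves $s$ and $t\in T_r$, then $u\in A_{r,t}$ and the value is nonpositive by hypothesis.
\end{itemize}

It remains to check the points of $K\setminus H_2$. These are of type (I) for $r'$ or for a rule leaving $s$, or of type (II) for the state $s$. At $([\delta_i]_{r'},c_{r'})$ the value is $-(1+|T_{r'}|)M-f(i)$. At $([\delta_i]_r,c_r)$, with $r$ leaving $s$, it is $0$. At a point of type (II) it is
\[
2E_\mu(f)-2\sum_{t\in T_r}E_{\mu'}(g_{r,t})\qquad\text{or}\qquad-2M-2\sum_{t\in T_r}E_{\mu'}(g_{r,t}),
\]
according to whether the entering rule is $r'$ or not. By \eqref{eq:step}, all these values are nonpositive for large $M$.

Lemma~\ref{lem:local} now gives $\psi\leq0$ on $H_1$. In particular $E_u(f)=\psi([u]_{r'},e_s)\leq0$ for all $u\in A_{r',s}$. \qed
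\end{proof}

\begin{remark}
Take all $g_{r,t}=0$, and let $-f$ be the indicator of a point of $\{0,1,2\}$. The theorem shows that the elements of a slice are nonnegative. So every slice is a closed convex set of distributions, the kind of object studied in \cite{Mio}.
\end{remark}

\section{Undecidability of the Hulls}\label{sec:hulls}

\subsection{Affine Rules}

Slices are convex, so lamination is free to mix the codes of different configurations. We make mixing useless by placing all codes on a parabola. Points in convex position serve a similar purpose in the undecidability proof for PCTL of Chodil and Ku\v{c}era \cite{CK}.

For $p,q\in[0,1]$, let $\gamma(p,q)$ be the distribution of the number of heads in two independent tosses with biases $p$ and $q$. It is symmetric and affine in each argument. Put $\gamma(\tau)=\gamma(\tau,\tau)$. The experiment $d_\tau=\big(\tau^2,\,-\tau(1-\tau),\,(1-\tau)^2\big)$ satisfies
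\begin{equation}\label{eq:polar}
E_{\gamma(p,q)}(d_\tau)=(p-\tau)(q-\tau),
\end{equation}
since both sides are affine in each of $p,q$ and agree on $\{0,1\}^2$.

\begin{definition}
Let $[l,h]\subseteq[0,1]$ have rational endpoints $l\leq h$, and let $\alpha:\R\to\R$ be a nonconstant rational affine map sending $[l,h]$ into $[0,1]$. A rule $r$ is \emph{affine}, with \emph{guard} $[l,h]$ and \emph{update} $\alpha$, if
\[
\Pi_r=\big\{\big(\gamma(p,q),\gamma(\alpha(p),\alpha(q))\big)\ \big|\ p,q\in\{l,h\}\big\}.
\]
An \emph{identity rule} has guard $[0,1]$ and the identity as its update.
\end{definition}

If $\tau=(1-\lambda)l+\lambda h$ lies in the guard, then $(\gamma(\tau),\gamma(\alpha(\tau)))\in\conv\Pi_r$, with coefficients $(1-\lambda)^2$, $2\lambda(1-\lambda)$ and $\lambda^2$. For an identity rule, $(\mu,\mu)\in\conv\Pi_r$ for every distribution $\mu$.

\begin{definition}
The \emph{accepted} and the \emph{rejected} pairs $(s,\tau)\in S\times[0,1]$ form the least sets closed under the following clauses.
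\begin{itemize}
\item $(s,\tau)$ is accepted if, for some affine rule $r$ leaving $s$, the guard contains $\tau$ and $(t,\alpha(\tau))$ is accepted for all $t\in T_r$.
\item $(s,\tau)$ is rejected if every rule $r$ leaving $s$ is affine and, for each of them, either the guard omits $\tau$ or $(t,\alpha(\tau))$ is rejected for some $t\in T_r$.
\end{itemize}
\end{definition}

\begin{theorem}[Simulation]\label{thm:sim}
Let $r'$ enter $s$, and let $z=([\gamma(\tau)]_{r'},e_s)$.
\begin{enumerate}
\item If $(s,\tau)$ is accepted, then $z\in K^{\lc}$. For rational $\tau$ the prelaminate can be chosen with rational weights.
\item If $(s,\tau)$ is rejected, then $z\notin K^{\qc}$.
\item If all rules are affine and $(s,\tau)$ is not rejected, then $z\in K^{\rc}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part 1 follows from Lemma~\ref{lem:split} by induction on acceptance.

For part 2 we show, by induction on rejection, that for some $\varepsilon>0$
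\begin{equation}\label{eq:gap}
ue_{A_{r',s}}(\varepsilon-d_\tau)\leq0\qquad\text{for all $r'$ entering $s$.}
\end{equation}
Since $E_{\gamma(\tau)}(d_\tau)=0$, this gives $z\notin\widehat K=K^{\qc}$. We apply Theorem~\ref{thm:prop} to $f=\varepsilon-d_\tau$. Let $r$ leave $s$, with guard $[l,h]$ and with update $\alpha$ of slope $a$. By \eqref{eq:polar}, the left side of \eqref{eq:step} is $\varepsilon-(p-\tau)(q-\tau)$, where $p,q\in\{l,h\}$.

If $\tau\notin[l,h]$, all the products $(p-\tau)(q-\tau)$ are positive. Then \eqref{eq:step} holds for small $\varepsilon$, with all $g_{r,t}=0$. Otherwise some $(t,\alpha(\tau))$ is rejected, and by induction it satisfies \eqref{eq:gap} with a constant $\varepsilon'>0$. Take $g_{r,t}=a^{-2}(\varepsilon'-d_{\alpha(\tau)})$ for this target, and $0$ for the others. The right side of \eqref{eq:step} is then
\[
a^{-2}\big(\varepsilon'-(\alpha(p)-\alpha(\tau))(\alpha(q)-\alpha(\tau))\big)=a^{-2}\varepsilon'-(p-\tau)(q-\tau),
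\]
so \eqref{eq:step} holds for $\varepsilon\leq a^{-2}\varepsilon'$. There are finitely many rules, so one $\varepsilon$ serves for all.

For part 3, let $\varphi$ be a test which is nonpositive on $K$. Let $c<\infty$ be the supremum of $\max(\varphi,0)$ over all points $z$ arising from pairs that are not rejected. Each such pair has a rule whose guard holds and whose successor pairs are not rejected. Lemma~\ref{lem:split} gives $c\leq c/2$, so $c=0$. \qed
\end{proof}

\begin{example}
Take states $s,t_1,t_2,t_3$. Let $s\to t_1$ have guard $[0,\frac13]$ and update $3\tau$, and let $s\to t_2$ have guard $[\frac23,1]$ and update $3\tau-2$. Add identity rules $t_1\to t_3$, $t_2\to t_3$ and $r':t_3\to s$. The set $K$ consists of $33$ matrices of size $19\times2$. By Theorem~\ref{thm:sim}, $([\gamma(\tau)]_{r'},e_s)$ lies in $K^{\rc}=K^{\qc}$ exactly when $\tau$ lies in the middle-thirds Cantor set. So this hull is not semialgebraic.

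Real-valued experiments are essential here. Every event is at least as probable under one of $\gamma(0),\gamma(\frac13),\gamma(1)$ as under $\gamma(\frac16)$. The first three distributions belong to the slice and the last does not.
\end{example}

\subsection{Counter Machines}

Two-counter machines simulate Turing machines under a computable encoding of the input \cite{Minsky}. We can therefore fix a deterministic two-counter machine, with an accepting and a rejecting halting state, which has the following property. Let $\Acc$ and $\Rej$ be the sets of $n$ for which it accepts and rejects when started with counters $(n,0)$. Then no decidable set contains $\Acc$ and misses $\Rej$. In particular $\Acc$ is infinite.

\begin{theorem}\label{thm:hulls}
There are $N$ and a finite $K\subseteq\Q^{N\times2}$ with the following property. Whenever $K^{\lc}\subseteq H\subseteq K^{\qc}$, membership of rational matrices in $H$ is undecidable, and $H$ is not semialgebraic.
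\end{theorem}
\begin{proof}
Encode counter values $(n,n')$ by $\tau=2^{-n}3^{-n'}$, and name each counter by its prime. We write an affine rule as (guard; update; targets).

For each nonempty $P\subseteq\{2,3\}$, introduce a state $V_P$. It has the rule $(\{1\};\tau;\emptyset)$ and, for each $a\in P$, the rule $([0,\frac1a];a\tau;V_P)$. For $\tau\in(0,1]$, induction on $\lfloor1/\tau\rfloor$ shows that $(V_P,\tau)$ is accepted if $1/\tau$ is a possibly empty product of primes from $P$, and is rejected otherwise.

Each control state $q$ of the machine receives the following rules.
\begin{itemize}
\item If $q$ increments counter $a$ and passes to $q'$, it has the rule $([0,1];\tau/a;q')$.
\item Suppose that $q$ passes to $q'$ when counter $a$ is zero, and otherwise decrements it and passes to $q''$. Let $b$ be the other prime. Then $q$ has the rules $([0,1];\tau;q',V_{\{b\}})$ and $([0,\frac1a];a\tau;q'',V_{\{2,3\}})$.
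\item The accepting state has the rule $([0,1];\tau;\emptyset)$. The rejecting state has no rule.
\end{itemize}
At a conditional instruction, the rule for the correct branch has its guard satisfied and its auxiliary target accepted. The other rule has its guard violated or its auxiliary target rejected. By induction on the length of the run, a configuration leading to acceptance is accepted, and one leading to rejection is rejected.

To obtain a network, replace each target $t$ of each rule by a fresh state $t'$, and add identity rules $t'\to t''\to t$ through another fresh state. This preserves acceptance and rejection. Now no rule enters its own source, and two rules share at most one state. Finally, add a fresh state $q_*$ and an identity rule $r_*$ from $q_*$ to the initial state $q_0$. Call this network $\mathcal N$, and let $K$ be its set.

Put $\tau_n=2^{-n}$ and $z_n=([\gamma(\tau_n)]_{r_*},e_{q_0})$. By Theorem~\ref{thm:sim}, the set $\{n\mid z_n\in H\}$ contains $\Acc$ and misses $\Rej$, so it is undecidable. If $H$ were semialgebraic, it would meet the parabola through the $z_n$ in finitely many points and arcs. The same set would then be finite or cofinite, and hence decidable. \qed
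\end{proof}

\section{Laminates and Secure Protocols}\label{sec:laminates}

Theorem~\ref{thm:hulls} does not yet answer Q2, because the weights of the prelaminate for $z_n$ depend on the whole run of the machine. We hide this dependence by adding a second branch whose weights can be adjusted.

\begin{theorem}\label{thm:lam}
For some $N$ there are a finite $K'\subseteq\Q^{N\times2}$ and a computable sequence of probability measures $\omega_n$ on $K'$, with rational weights, such that:
\begin{itemize}
\item if $n\in\Acc$, then $\omega_n$ is a prelaminate;
\item if $n\in\Rej$, then $\omega_n$ is not a gradient Young measure.
\end{itemize}
Hence each of the properties of being a prelaminate, a laminate and a gradient Young measure is undecidable for rational measures on $K'$.
\end{theorem}
\begin{proof}
Keep the notation of the previous proof. For $n\in\Acc$, let $\nu_n$ be a rational prelaminate on $K$ with barycenter $z_n$. Fix $n_1,\dots,n_k\in\Acc$ such that $\nu_{n_1},\dots,\nu_{n_k}$ is an affine basis of the affine span of all these measures. This is a finite amount of rational data, independent of the input. For $n\in\Acc$ write
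\[
\nu_n=\sum_j\lambda_j(n)\nu_{n_j},\qquad\sum_j\lambda_j(n)=1 .
\]
Taking barycenters gives $\gamma(\tau_n)=\sum_j\lambda_j(n)\gamma(\tau_{n_j})$. Three points of a parabola are not collinear, so $k\geq3$.

Let $\kappa_1(n),\kappa_2(n),\kappa_3(n)$ be the values at $\tau_n$ of the Lagrange polynomials with nodes $\tau_{n_1},\tau_{n_2},\tau_{n_3}$, and put $\kappa_j(n)=0$ for $j>3$. These rational numbers are computable for every $n$. Since $\gamma(\tau)$ is quadratic in $\tau$,
\[
\gamma(\tau_n)=\sum_j\kappa_j(n)\gamma(\tau_{n_j}),\qquad\sum_j\kappa_j(n)=1.
\]
The $\nu_n$ and the $\tau_n$ range over bounded sets, so one constant $\Lambda$ bounds all $|\lambda_j(n)|$ and $|\kappa_j(n)|$. Put $\bar\mu=\frac1k\sum_j\gamma(\tau_{n_j})$, and fix $d\geq1$ with $4^{1-d}\leq1/(2k\Lambda)$.

Extend $\mathcal N$ by fresh states $s_{-1},s_0,p,p_1,\dots,p_d$ and the identity rules
\[
r_0:s_{-1}\to s_0,\qquad s_0\to\{p_1,p\},\qquad p_1\to p_2\to\dots\to p_d\to q_* .
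\]
Add one further rule $p\to q_*$, with the pairs $(\delta_i,\bar\mu)$ for $i=0,1,2$. It can turn any distribution into $\bar\mu$. The result is a network, and its set $K'$ contains $K$ after padding with zeros.

Let $z'_n=([\gamma(\tau_n)]_{r_0},e_{s_0})$ and $\bar z=([\bar\mu]_{r_*},e_{q_0})$. Apply Lemma~\ref{lem:split} along both routes from $s_0$ to $q_0$. This gives a prelaminate
\begin{equation}\label{eq:entry}
\rho_n+a\,\delta_{z_n}+b\,\delta_{\bar z},\qquad a=\tfrac16\,4^{-d-1},\quad b=\tfrac16\,4^{-2},
\end{equation}
with barycenter $z'_n$. Here $\rho_n$ is a rational measure on $K'$, computable from $n$. Define
\[
\omega_n=\rho_n+\sum_j\Big(a\,\kappa_j(n)+\frac bk\Big)\nu_{n_j}.
\]
The coefficients are positive by the choice of $d$, so $\omega_n$ is a probability measure.

Let $\psi$ be affine in each argument. A prelaminate integrates $\psi$ to its value at the barycenter, and $\psi(\cdot,e_{q_0})$ is affine. Comparing $\omega_n$ with \eqref{eq:entry} therefore gives
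\begin{equation}\label{eq:minors}
\int\psi\,d\omega_n=\psi(z'_n).
\end{equation}
In particular $\omega_n$ has barycenter $z'_n$.

If $n\in\Rej$, then $(s_0,\tau_n)$ is rejected, by way of $p_1$. So $z'_n\notin(K')^{\qc}$, and $\omega_n$ is not a gradient Young measure.

If $n\in\Acc$, put $\beta_j=\frac1k+\frac ab(\kappa_j(n)-\lambda_j(n))$. Then $\beta_j\geq0$, $\sum_j\beta_j=1$ and $\sum_j\beta_jz_{n_j}=\bar z$. The points $z_{n_j}$ share their second component, so $\sum_j\beta_j\nu_{n_j}$ is a prelaminate with barycenter $\bar z$. In \eqref{eq:entry}, replace $\delta_{\bar z}$ by this measure and $\delta_{z_n}$ by $\nu_n$. The resulting prelaminate is $\omega_n$. \qed
\end{proof}

We turn to Q4, in the model of perfect security against honest but curious parties who both receive the output.

\begin{definition}
A \emph{randomized function} is a finite table of rational probabilities $p(z\mid i,j)$ of output $z$ when Alice holds $i$ and Bob holds $j$. A \emph{protocol} is a finite tree whose leaves are labeled by outputs. At each inner node a designated party publicly chooses a child, with probabilities depending on its own input. The protocol computes $p$ \emph{securely} if the output has law $p(\cdot\mid i,j)$, and the law of the leaf given $(i,j,z)$ is determined both by $(i,z)$ and by $(j,z)$.
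\end{definition}

The correspondence between protocols and lamination used below is that of \cite{BKMN}. We spell out the case we need.

\begin{corollary}
It is undecidable whether a randomized function has a secure protocol, even for fixed input and output alphabets.
\end{corollary}
\begin{proof}
Choose an integer $c>0$ such that all coordinates of points of $K'$ exceed $-c$. For a vector $x$ with coordinate sum $1$, let $\tilde x$ be $(x_i+c)_i$ normalized to sum $1$. This is an affine bijection of the hyperplane of such vectors. Write $z'_n=(x_*,y_*)$, and for $z=(x,y)$ in the support of $\omega_n$ set
\[
p_n(z\mid i,j)=\omega_n(z)\,\frac{\tilde x(i)\,\tilde y(j)}{\tilde x_*(i)\,\tilde y_*(j)}>0 .
\]
By \eqref{eq:minors} this is a randomized function. We show that it has a secure protocol exactly when $\omega_n$ is a prelaminate. The result then follows from Theorem~\ref{thm:lam}.

Suppose that a secure protocol is given. Draw the inputs independently from $\tilde x_*$ and $\tilde y_*$. The output $z=(x,y)$ then has probability $\omega_n(z)$, and the inputs have law $\tilde x\otimes\tilde y$ given this output. At every node the conditional law of the inputs is a product. A move decomposes the moving party's factor into a convex combination and leaves the other factor fixed. Since $p_n>0$, security means that the leaf is independent of the inputs given $z$. So the conditional law at each reachable leaf labeled $z$ is $\tilde x\otimes\tilde y$. Undoing the affine bijections, the tree exhibits $\omega_n$ as a prelaminate.

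Conversely, take a tree for the prelaminate $\omega_n$, without branches of weight zero. Its labels lie in $\conv K'$, so their normalized components are positive. At a splitting $x=\lambda x_1+(1-\lambda)x_2$, let Alice choose the first child with probability $\lambda\tilde x_1(i)/\tilde x(i)$. Let Bob treat splittings of $y$ likewise. By telescoping, a leaf of weight $w$ labeled $z$ is reached with probability $\frac{w}{\omega_n(z)}\,p_n(z\mid i,j)$. This protocol computes $p_n$ securely. \qed
\end{proof}

\section{Sets without Rank-One Connections}\label{sec:trivial}

To settle Q3 we delete the points of $K$ and arrange for them to be regenerated from the queried point. The configuration then either sustains itself, like the four matrices of \cite{Tartar}, or collapses completely.

\begin{proposition}\label{prop:feedback}
Let $K=\{(x_k,y_k)\mid1\leq k\leq m\}$ and $z=(x_0,y_0)$ be rational. Assume that all these components have coordinate sum $1$ and that $x_1,\dots,x_m$ are distinct. Using $m+3$ further coordinates, one can compute a set $L$ of $3m+3$ rational points, without rank-one connections, such that $\widehat L\neq L$ if and only if $z\in\widehat K$.
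\end{proposition}
\begin{proof}
Adjoin basis vectors $\xi,\xi'$ to $X$ and $\eta,\eta_1,\dots,\eta_m$ to $Y$. Put $\lambda_k=\frac k{m+1}$ and $\zeta_k=(1-\lambda_k)\xi+\lambda_k\xi'$. Let $L$ consist of
\begin{gather*}
(2\xi-x_0,\,y_0),\qquad(\xi,\,2\eta-y_0),\qquad(\xi',\,\eta),\\
(\zeta_k,\,2\eta_k-\eta),\qquad(2x_k-\zeta_k,\,\eta_k),\qquad(x_k,\,2y_k-\eta_k)\qquad(1\leq k\leq m).
\end{gather*}
No two of these points share a component. For each $k$ consider the path
\begin{equation}\label{eq:path}
z,\quad(\xi,y_0),\quad(\xi,\eta),\quad(\zeta_k,\eta),\quad(\zeta_k,\eta_k),\quad(x_k,\eta_k),\quad(x_k,y_k).
\end{equation}
Each point after the first lies strictly inside a rank-one segment from its predecessor to a point of $L$, and the last is a midpoint. So a test $\varphi$ which is nonpositive on $L$ satisfies $\varphi(x_k,y_k)\leq\frac12\max(\varphi(z),0)$. If $z\in\widehat K$, we also have $\varphi(z)\leq\max_k\varphi(x_k,y_k)$, whence $\varphi(z)\leq0$. In this case $z\in\widehat L\setminus L$.

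Now assume $z\notin\widehat K$. We prove $\widehat L=L$ in three steps.

\emph{Confinement.} Let $(x,y)\in\widehat L$. By (T1), both components have coordinate sum $1$, and $x\otimes y$ lies in the span of the corresponding tensors of points of $L$. This span is contained in
\[
(X\otimes Y+\R\,\xi\otimes y_0)\ \oplus\ \langle\xi,\xi'\rangle\otimes\eta\ \oplus\ \bigoplus_k\langle\zeta_k,x_k\rangle\otimes\eta_k ,
\]
where angle brackets denote linear span. Write $y=y^\circ+v\eta+\sum_kv_k\eta_k$ with $y^\circ\in Y$. It follows that:
\begin{itemize}
\item if $y^\circ\neq0$, then $x\in X+\R\xi$, and moreover $x\in X$ or $y^\circ\in\R y_0$;
\item if $v\neq0$, then $x\in\langle\xi,\xi'\rangle$;
\item if $v_k\neq0$, then $x\in\langle\zeta_k,x_k\rangle$.
\end{itemize}
The only nonzero pairwise intersections of the spaces $X+\R\xi$, $\langle\xi,\xi'\rangle$ and $\langle\zeta_k,x_k\rangle$ are $\R\xi$, $\R x_k$ and $\R\zeta_k$.

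Call the five middle points of each path \eqref{eq:path} \emph{junctions}. We conclude that $\widehat L$ is covered by the following closed \emph{pieces}: the lines through consecutive junctions, and the set
\[
W=(X\times Y)\ \cup\ \big((X+\R\xi)\times\{y_0\}\big)\ \cup\ \bigcup_k\big(\{x_k\}\times(Y+\R\eta_k)\big).
\]
Note that $(\xi,\eta)$ and all the $(\zeta_k,\eta)$ lie on one line. Pieces meet only at junctions, and each junction lies in exactly two pieces. Each line contains one point of $L$. The points of $L$ in $W$ are $(2\xi-x_0,y_0)$ and the $(x_k,2y_k-\eta_k)$.

\emph{No junction lies in $\widehat L$.} By Lemma~\ref{lem:local}, a junction is excluded if some test is positive at it and is nonpositive, within its two pieces, at the points of $L$ and at the other junctions not yet excluded.

Begin with $(\xi,y_0)$. Choose a test $\varphi$ on $X\times Y$ with $\varphi\leq0$ on $K$ and $\varphi(z)=2$. Let $\pi$ denote the linear projections onto $X$ and $Y$ given by $\xi,\xi'\mapsto x_0$, $\eta\mapsto y_0$ and $\eta_k\mapsto y_k$. Writing $x_\xi$ for the $\xi$-coordinate of $x$, and so on, consider the test
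\[
\varphi(\pi x,\pi y)-x_\xi-y_\eta .
\]
Its value at $(\xi,y_0)$ is $1$. Its values at $(2\xi-x_0,y_0)$, $(\xi,\eta)$ and $(\xi,2\eta-y_0)$ are $0$, $0$ and $-1$. At $(x_k,\eta_k)$ and $(x_k,2y_k-\eta_k)$ it equals $\varphi(x_k,y_k)\leq0$. This excludes $(\xi,y_0)$.

Next treat $(\xi,\eta)$, then $(\zeta_1,\eta),\dots,(\zeta_m,\eta)$ in this order, and then the points $(\zeta_k,\eta_k)$. Each time, the finitely many points to be checked lie on two open rays issuing from the junction in independent directions. So an affine test excludes the junction. Finally, $(x_k,\eta_k)$ is excluded by the affine test $y_{\eta_k}+x_{\xi'}/\lambda_k$.

\emph{Collapse.} The pieces now cut $\widehat L$ into disjoint closed sets. By Lemma~\ref{lem:local}, each of these is contained in the hull of the points of $L$ in its piece. For a line this is a single point.

The points $(a_i,b_i)$ of $L\cap W$ have distinct $a_i$ and linearly independent $b_i$. If $(x,y)$ is in their hull, (T1) gives $x\otimes y=\sum_ic_i\,a_i\otimes b_i$ for some reals $c_i$. Summing over the coordinates of the first factor yields $y=\sum_ic_ib_i$. Hence $c_i(x-a_i)=0$ for all $i$. So exactly one $c_i$ is nonzero, it equals $1$, and $(x,y)=(a_i,b_i)$. \qed
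\end{proof}

\begin{theorem}\label{thm:trivial}
For some fixed $N$ and $\ell$, the following properties of a set $L\subseteq\Q^{N\times2}$ of $\ell$ matrices without rank-one connections are undecidable:
\begin{enumerate}
\item $L^{\rc}=L$;
\item $L^{\qc}=L$;
\item every gradient Young measure supported in $L$ is a Dirac measure.
\end{enumerate}
\end{theorem}
\begin{proof}
In Definition~\ref{def:K}, distinct points have distinct first components. So Proposition~\ref{prop:feedback} applies to the set $K$ and the points $z_n$ from the proof of Theorem~\ref{thm:hulls}. Together with Proposition~\ref{prop:qc}, this settles the first two properties.

For the sets $L$ so obtained, the third property is equivalent to them. If $L^{\rc}\neq L$, then $L$ supports a laminate which is not Dirac. If $\widehat L=L$, a gradient Young measure $\nu$ on $L$ has its barycenter $a$ in $L$. Apply (T2) to a small sphere around $a$, and glue with the constant $1$ by (T3). This gives a test equal to $1$ at $a$ and to $0$ on the rest of $L$. Jensen's inequality yields $\nu(\{a\})=1$. \qed
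\end{proof}

\begin{remark}
Every point of $L$ has a new coordinate of absolute value at least $1$. The distance from $z_n$ to $L^{\rc}$ is therefore either $0$ or at least $1$. Consequently no algorithm, given $L$, produces a finite rational set within Hausdorff distance $\frac13$ of $L^{\rc}$.
\end{remark}

\section{Generalization to Other Matrix Sizes}

Theorems~\ref{thm:hulls}, \ref{thm:lam} and \ref{thm:trivial} extend to $m\times n$ matrices, for all $m\geq N$ and $n\geq2$, by padding with zeros. Padding preserves prelaminates and laminates, and a quasiconvex function of an $N\times2$ submatrix is quasiconvex by Fubini's theorem. The statements about lamination hulls, rank-one convex hulls, prelaminates and laminates also hold for the transposed sizes.

The value of $N$ depends on the size of the chosen counter machine, and we have not tried to reduce it. Our results do not decide Q1 or Q2 for $2\times2$ or $3\times3$ matrices. The confinement argument of Lemma~\ref{lem:cells} gives each rule its own coordinates, so those cases would need a different construction.

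\end{document}
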